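\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\qed{\hfill$\Box$\medskip}

\begin{document}

\title{\large\bf Finite Time Blowup for the Defocusing NLS in All Dimensions $d\geq 3$\\ and Its Applications to Modulation Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sugimoto and Wang \cite{SuWa} proved that the equation $iu_t+\Delta u=|u|^{2\kappa}u$ is globally well-posed for small data in the scaling limits of modulation spaces. We show that smallness cannot be dropped, although the equation is defocusing. For every $d\geq 3$ and every sufficiently large integer $\kappa$, there are radial Schwartz data on $\R^d$, and smooth data on every flat $d$-torus, whose solutions blow up in finite time. To our knowledge, blowup from smooth data was previously known only in some dimensions $d\geq5$. The singularity is formed by the collapse of an empty spherical cavity.\\

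{\bf Keywords:} Defocusing NLS; energy-supercritical blowup; cavity collapse; modulation spaces.\\

{\bf MSC 2020:} 35Q55, 35B44, 35Q31, 42B35.
\end{abstract}

\section{Introduction}

Let $\mathscr{S}$ denote the Schwartz class on $\R^d$, and let $\Box_{j,k}$, $k\in\mathbb{Z}^d$, be the smooth decomposition of the frequency space into cubes of side $2^j$. Put $\|f\|_{M^{[j]}_{p,q}}=\|\,\|\Box_{j,k}f\|_p\|_{\ell^q_k}$. For $j=0$ this is the norm of Feichtinger's modulation space $M^0_{p,q}$ \cite{Fei83}. Starting from the work of B\'enyi and Oh \cite{BeOh20}, Sugimoto and Wang \cite{SuWa} introduced the larger spaces $\mathscr{M}^\mu_{p,q,r}$ with the norm
$$
\|f\|_{\mathscr{M}^\mu_{p,q,r}}=\inf\Big\{\big\|2^{j\mu}\|f_j\|_{M^{[j]}_{p,q}}\big\|_{\ell^r_j}:\ f=\sum_{j\leq0}f_j\Big\}.
$$
They applied these spaces to NLS with either sign, in particular to the defocusing equation
\begin{align}\label{NLS}
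iu_t+\Delta u=|u|^{2\kappa}u,\quad u(0)=u_0,\quad \kappa\in\mathbb{N}.
\end{align}
For $0\leq\mu<d/p$ they proved local well-posedness in $\mathscr{M}^\mu_{p,1,r}$, together with a blowup alternative. For $0\leq\mu<d/2-1/\kappa$ they proved global well-posedness for small data in $\mathscr{M}^\mu_{2,1,r}$. The upper endpoints are included if $r=1$. These results extend those of \cite{BeOk09,WaHud07}.

The main question left open by this theory is whether large solutions of \eqref{NLS} are global (cf. \cite{RSW12}). For the cubic equation on the line the answer is positive in many modulation spaces \cite{CHKP17,OhWa20,Kl26,KWXZ26}. For the cubic equation on $\R^3$ it is positive in $H^s$, $s>1/2$ \cite{SuZh26}. In these cases the difficulty lies in the roughness or the slow decay of the data. The theorems of \cite{SuWa} also cover the energy-supercritical range $d\geq3$, $\kappa>2/(d-2)$. There the question is nontrivial already for Schwartz data, and it is a well-known problem of Bourgain \cite{Bo00}.

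Tao \cite{Ta18} constructed blowup solutions for certain defocusing systems. For the scalar equation \eqref{NLS}, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS22} proved blowup for $(d,\kappa)=(5,4),(6,2),(8,1),(9,1)$. Non-radial and periodic versions were given in \cite{CGSS24}, and stable blowup on the twelve-dimensional torus was obtained for a large power in \cite{OA26}. The idea of \cite{MRRS22} is to write NLS as the compressible Euler equation with a quantum pressure. That pressure is negligible for a flow which concentrates at the scale $(T-t)^\beta$ with $\beta<1/2$. The smooth radial implosions used in \cite{MRRS22} satisfy this condition only if $d\geq5$. To our knowledge the dimensions $d=3,4$ have remained open for every supercritical power.

We will show that \eqref{NLS} has blowup solutions with Schwartz data in every dimension $d\geq3$, as soon as $\kappa$ is large. They satisfy
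$$
\|u(t)\|_\infty\sim(T-t)^{-(1-\beta)/\kappa}
$$
with $\beta$ close to $2/(d+2)$; see Theorem \ref{main}. It follows that the blowup alternative of \cite{SuWa} does occur for the defocusing equation, and that their range of $\mu$ for small data cannot be enlarged; see Corollary \ref{modcor}. Our lower bound for $\kappa$ is not explicit, and we do not claim that the blowup is stable.

We keep the hydrodynamic point of view of \cite{MRRS22}, but use a different flow. For large $\kappa$ the fluid is nearly incompressible. An empty spherical cavity in an incompressible fluid collapses with $\beta=2/(d+2)$, as Rayleigh \cite{Ra17} found for $d=3$. This exponent is less than $1/2$ exactly when $d\geq3$. Self-similar cavities in a compressible fluid were studied, partly numerically, by Hunter \cite{Hu60} and Lazarus \cite{La81}. We give an existence proof for large $\kappa$.

The price of this choice is a vacuum boundary, at which the quantum pressure is not negligible. We resolve it by a Painlev\'e type layer, which is familiar from the ground states of trapped condensates \cite{DPS96,GaPe11}. Here the layer moves and shrinks, and we match it to the Euler flow to all orders. The approximate solution is then corrected by solving from the blowup time, in the manner of Merle \cite{Me90}. This requires a linear estimate which loses only a fixed power of $T-t$ in spite of the vacuum. We obtain it by combining a modulated energy (cf. \cite{Br00}) with the factorization of Lassoued and Mironescu \cite{LaMi99}.\\

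Our notation is as follows. $A\lesssim B$ means $A\leq CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. From Section \ref{Outer} on, constants may depend on $d$ and $\kappa$. A function is {\it flat} at a point if all its derivatives vanish there. A function of $(t,x)$ is {\it negligible} on a set if it and each of its derivatives are $O(t^N)$ there as $t\to0$, for every $N$. All asymptotic expansions may be differentiated term by term. A {\it Borel sum} of an asymptotic series is obtained by multiplying its terms by cutoffs whose supports shrink sufficiently fast. Besides the stable manifold theorem and the local theory of NLS in $H^k$, $k>d/2$, we use only the following result, stated after a rescaling.

\begin{prop}[\rm Hastings and McLeod \cite{HaMc80}]\label{HM}
Let $\kappa,g>0$. The equation $\frac12A''=A^{2\kappa+1}-g\eta A$ has a positive solution on $\R$ such that $A(\eta)/(g\eta)^{1/2\kappa}\to1$ as $\eta\to+\infty$, and $A(\eta)/{\rm Ai}(-(2g)^{1/3}\eta)$ has a positive limit as $\eta\to-\infty$.
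\end{prop}

Section \ref{Cavity} constructs the Euler flow, and Section \ref{Outer} treats its linearization. The boundary layer is studied in Section \ref{Inner} and is matched to the Euler flow in Section \ref{Approx}. Section \ref{Energy} contains the linear estimates. The main theorem is stated and proved in Section \ref{Blowup}. An ODE lemma is left to the Appendix.

\section{Self-similar cavities}\label{Cavity}

\subsection{The equations}

We reverse time and place the singularity at $t=0$. If $u$ solves
\begin{align}\label{NLS2}
iu_t+\tfrac12\Delta u=|u|^{2\kappa}u,\quad 0<t\leq T,
\end{align}
then $\overline{u(T-t,x/\sqrt2)}$ solves \eqref{NLS} on $[0,T)$. For $u=e^{\vartheta+i\phi}$ we have $iu_t+\frac12\Delta u-|u|^{2\kappa}u=(-\mathcal{R}_1+i\mathcal{R}_2)u$, where
\begin{align}\label{R12}
\begin{split}
\mathcal{R}_1&=\phi_t+\tfrac12|\nabla\phi|^2+e^{2\kappa\vartheta}-\tfrac12(\Delta\vartheta+|\nabla\vartheta|^2),\\
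\mathcal{R}_2&=\vartheta_t+\nabla\phi\cdot\nabla\vartheta+\tfrac12\Delta\phi.
\end{split}
\end{align}
For $0<\beta<1/2$, denote
$$
\alpha=\frac1\beta,\quad g=\beta(1-\beta),\quad \nu=\frac23(1-2\beta),\quad c_0=\frac{d\beta}2-\frac{1-\beta}\kappa .
$$
We will use the variables
\begin{align}\label{var}
\varrho=|x|,\quad s=\log t,\quad \delta=t^\nu,\quad y=\varrho t^{-\beta},\quad z=y-1,\quad \eta=z/\delta,\quad \tau=t\varrho^{-\alpha}=y^{-\alpha}.
\end{align}
Let
\begin{align}\label{ansatz}
\phi=t^{2\beta-1}\Big(\frac\beta2y^2-\frac{g}{2(1-2\beta)}+\Psi(s,y)\Big),\quad \vartheta=\frac{\beta-1}\kappa s+\theta(s,y).
\end{align}
Then $\mathcal{R}_1=t^{2\beta-2}E_1$ and $\mathcal{R}_2=t^{-1}E_2$, where, with $\Delta_y=\partial_y^2+\frac{d-1}y\partial_y$,
\begin{align}\label{E12}
\begin{split}
E_1&=\Psi_s-(1-2\beta)\Psi+\tfrac12\Psi_y^2-\tfrac g2(y^2-1)+e^{2\kappa\theta}-\tfrac12\delta^3(\Delta_y\theta+\theta_y^2),\\
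E_2&=\theta_s+c_0+\Psi_y\theta_y+\tfrac12\Delta_y\Psi .
\end{split}
\end{align}
By the {\it Euler equation} we mean the system $E_1=E_2=0$ without the term containing $\delta^3$.

\subsection{Existence of the profile}

\begin{prop}\label{profile}
Let $d\geq3$ and $\epsilon_0>0$. For all sufficiently large $\kappa$ there exist $\beta\in(0,1/2)$ with $|\beta-2/(d+2)|<\epsilon_0$ and $\Psi_0,h\in C^\infty[1,\infty)$ such that, with $w=\Psi_0'$, the following hold.
\begin{itemize}
\item[\rm (i)] $\Psi_0(1)=w(1)=h(1)=0$ and $h'(1)=g$. For $y>1$ we have $h>0$, and $\Psi_0$, $\theta_0:=\frac1{2\kappa}\log h$ solve the Euler equation.
\item[\rm (ii)] $\kappa h-w^2$ has exactly one zero $y_*$ in $(1,\infty)$. It is simple, and $w(y_*)<0$.
\item[\rm (iii)] The corresponding functions \eqref{ansatz} have the form
$$
\phi=\varrho^{2-\alpha}\phi_0(\tau),\quad \vartheta=\frac{1-\alpha}\kappa\log\varrho+\vartheta_0(\tau),\quad \phi_0,\vartheta_0\in C^\infty[0,1).
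$$
\end{itemize}
\end{prop}

{\it Proof.} Put $\varepsilon=1/\kappa$ and $\alpha_0=(d+2)/2$. We solve
\begin{align}\label{wh}
ww'-(1-2\beta)w-gy+h'=0,\qquad \varepsilon\frac{wh'}h+w'+\frac{d-1}yw+2c_0=0
\end{align}
with $w(1)=h(1)=0$, and take $\Psi_0=\int_1^yw$. Then $E_2=0$, while $E_1$ is constant and vanishes at $y=1$. Write
$$
w=\beta y(U-1),\quad h=\beta^2y^2H,\quad U=\varepsilon W,\quad H=\varepsilon Z,\quad \xi=\log y.
$$

{\it Step 1: the vacuum boundary.} Let $w=z\tilde w$ and $h=z\tilde h$. Solving \eqref{wh} for $(w',h')$, we get $z\partial_z(\tilde w,\tilde h)=\mathcal{F}(z,\tilde w,\tilde h)$. Here $\mathcal{F}$ is analytic for $z$ near $0$ and $\tilde h>0$, and
$$
\mathcal{F}(0,\tilde w,\tilde h)=\big(-2c_0-\tilde w-\varepsilon g\tilde w/\tilde h,\ g-\tilde h\big).
$$
This field vanishes at $(-2c_0/(1+\varepsilon),g)$, with eigenvalues $-1-\varepsilon$ and $-1$. Add $z$ as a third unknown. The one-dimensional unstable manifold gives a solution of \eqref{wh} which is smooth at $y=1$ and satisfies $h'(1)=g$. It depends continuously on $(\varepsilon,\alpha)$, including $\varepsilon=0$. Away from $y=1$ the system is regular as long as $h>\varepsilon w^2$.

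For $\varepsilon=0$ we find $U=y^{-d}$ and $H_\xi+2H=(d-1)U^2-(d-\alpha)U$. Hence
\begin{align}\label{Rayleigh}
\frac HU=\frac{1-U}2+\frac{\alpha-\alpha_0}{d-2}\big(U^{2/d-1}-1\big).
\end{align}
Let $U_1>0$ be small. Let $I$ be the interval of those $\alpha$ for which \eqref{Rayleigh} lies in $[1/10,2]$ at $U=U_1$. It shrinks to $\alpha_0>2$ as $U_1\to0$. For $\alpha\in I$ the right side of \eqref{Rayleigh} is positive on $[U_1,1)$. This is clear if $\alpha\geq\alpha_0$, and follows from concavity if $\alpha<\alpha_0$. So, for $\varepsilon$ small depending on $U_1$, the solution reaches $U=U_1$ transversally, with $h>\varepsilon w^2$ on the way. The value of $H/U$ there is continuous in $\alpha\in I$, and converges to \eqref{Rayleigh} uniformly as $\varepsilon\to0$.

{\it Step 2: the sonic point.} Denote $D=Z-(1-U)^2$, so that $\kappa h-w^2=\beta^2y^2D$. Where $D\neq0$, \eqref{wh} is equivalent to $DW_\xi=N_1$, $DZ_\xi=N_2$, with
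\begin{align*}
N_1&=W(1-U)(\alpha-U)-Z(dW-2\alpha+2),\\
N_2&=Z\big((d-1)UW-(d-\alpha)W+2(1-U)(\alpha-U)-2Z\big).
\end{align*}
We study the planar system $(\dot W,\dot Z)=(N_1,N_2)$. Put $\sigma=d/2-1$ and $k_d=d(d+2)/(d-2)$. For $(\varepsilon,\alpha)=(0,\alpha_0)$ it has the equilibrium $(d/\sigma,1)$, with Jacobian matrix
$$
\begin{pmatrix}-\sigma&-k_d\\-\sigma&-2\end{pmatrix}.
$$
This is a saddle, and its stable direction has positive slope. For nearby parameters it persists as a saddle $(W_*,Z_*)$. In the identity
$$
(U-1)N_1+N_2=D\,\big(W(\alpha-U)-2Z\big)
$$
the last factor is close to $k_d-2\neq0$ at the saddle. Therefore $D(W_*,Z_*)=0$.

{\it Step 3: shooting.} Let $\omega=W-W_*$, $\zeta=Z-Z_*$ and $S=\zeta/\omega$. Consider the triangle
$$
\mathscr{T}=\{\omega>0,\ \varepsilon W\leq U_1,\ 1/5\leq S\leq1\}.
$$
We have $D>0$ in $\mathscr{T}$. Let $o(1)$ stand for quantities which tend to $0$ uniformly in $\mathscr{T}$ as $U_1+\varepsilon+|\alpha-\alpha_0|\to0$. Subtracting the values of $N_1$ and $N_2/Z$ at the saddle, we get
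$$
\dot\omega=-(\sigma+d\zeta+o(1))\omega-(k_d+o(1))\zeta,\qquad
\dot\zeta=-(1+\zeta+o(1))\big((\sigma+o(1))\omega+2\zeta\big).
$$
It follows that $\dot\omega\leq-\sigma\omega/2$ and
$$
\dot S=k_dS^2+(\sigma-2)S-\sigma+\sigma(2S-1)\zeta+o(1)(1+\zeta).
$$
Without the last term, the right side equals $k_d-2+\sigma\zeta$ at $S=1$, and $\frac1{25}(k_d-10(d-1))-\frac35\sigma\zeta$ at $S=1/5$. We have $2<k_d<10(d-1)$ for $d\geq3$. So the flow leaves $\mathscr{T}$ transversally through both of these sides.

Fix $U_1$ small and then take $\varepsilon$ small. The orbit of Step 1 arrives at $U=U_1$ with $S=H/U_1+O(\varepsilon/U_1)$. Hence there is a closed subinterval of $I$ on which this value of $S$ lies in $[1/5,1]$, and equals $1/5$ at one end and $1$ at the other. The values of $\alpha$ for which the orbit leaves through $S=1/5$, and through $S=1$, form two disjoint, nonempty, relatively open subsets of this interval. By connectedness, for some $\alpha$ the orbit never leaves $\mathscr{T}$. It then converges to the saddle.

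The stable manifold is a smooth graph over $\omega$ with positive slope. Along it both $\dot\omega$ and $D$ have simple zeros at $\omega=0$, and $\omega_\xi=\dot\omega/D$ is smooth and negative. Thus the solution reaches the saddle at a finite $y_*$. It continues smoothly along the other branch of the stable manifold, and $D$ has a simple zero at $y_*$. Also $w(y_*)<0$, because $U<1$ there.

{\it Step 4: the supersonic part.} Just beyond $y_*$ we have $D<0$, so the solution follows the field $-(N_1,N_2)$. For $(\varepsilon,\alpha)=(0,\alpha_0)$ this field is
$$
\big((dZ-\alpha_0)W-dZ,\ \ Z(\sigma\omega+2\zeta)\big).
$$
The branch enters the region $\{\omega<0,\ 0<Z<1\}$. This region is invariant, because the first component equals $k_d\zeta<0$ on $\omega=0$ and the second is negative. So $Z$ decreases to $0$. The first equation is linear in $W$ and gives $W\to0$. The origin is a sink of this field. By the continuous dependence of the stable manifold, the branch also converges to the origin for all nearby $(\varepsilon,\alpha)$, with $Z>0$ and $D<0$ along it. We take $U_1$ and $\varepsilon$ small enough for this to apply. This proves (i) and (ii).

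{\it Step 5: infinity.} Near the origin,
$$
W_\xi=-\alpha W+O(W^2+Z),\qquad Z_\xi=Z\big(-2\alpha+O(|W|+Z)\big),
$$
with analytic right sides. Since $\tau=e^{-\alpha\xi}$, the functions $W/\tau$ and $\log(Z/\tau^2)$ are bounded as $\tau\to0$. They solve a system of ODEs in $\tau$ which is regular at $\tau=0$, so they are smooth up to $\tau=0$. Now (iii) follows from
$$
e^{2\kappa\vartheta}=\varepsilon\beta^2\varrho^{2-2\alpha}\frac Z{\tau^2},\qquad
\phi=\frac{\beta^2\varrho^{2-\alpha}}{1-2\beta}\cdot\frac{U^2/2-U+\varepsilon Z}\tau,
$$
where the second identity is the equation $E_1=0$. \qed

From now on we fix an integer $\kappa\geq2$ and a profile satisfying (i)--(iii). The size of $\kappa$ plays no further role.

\section{The linearized Euler equation}\label{Outer}

All exponents $m,n,j$ below belong to $\kappa^{-1}\mathbb{Z}$. For $y>1$ we look for a formal solution of $E_1=E_2=0$ of the form
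\begin{align}\label{outer}
\Psi=\sum_{m\geq0}\delta^m\Psi_m(s,y),\qquad\theta=\sum_{m\geq0}\delta^m\theta_m(s,y),
\end{align}
with coefficients which are polynomials in $s$. Recall that $\partial_s\delta=\nu\delta$. For $m>0$, the equations at order $\delta^m$ are equivalent to
\begin{align}
&(\partial_s+m\nu-1+2\beta+w\partial_y)\Psi_m+2\kappa h\theta_m=f_m,\label{hier1}\\
&\mathcal{L}(\partial_s+m\nu)\Psi_m=F_m,\label{hier2}
\end{align}
where
$$
\mathcal{L}(\lambda)=\kappa h\Delta_y+h'\partial_y-\Big(\lambda+w\partial_y-\frac{wh'}h\Big)(\lambda-1+2\beta+w\partial_y).
$$
Indeed, \eqref{hier1} comes from $E_1$, and \eqref{hier2} comes from $2\kappa hE_2$ after $\theta_m$ is eliminated. The functions $f_m,F_m$ are polynomials in $h$, $1/y$, the terms of order less than $m$, and their derivatives. If $m<3$ and all terms of order $0<m'<m$ vanish, then $f_m=F_m=0$.

Since $wh'/h$ is smooth on $[1,\infty)$, we can write
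\begin{align}\label{Lform}
\mathcal{L}(\lambda)=p_0\partial_y^2+(p_1-2\lambda w)\partial_y-(\lambda^2+p_2\lambda+p_3)
\end{align}
with real $p_i\in C^\infty[1,\infty)$. Here $p_0=\kappa h-w^2$, $p_0'(1)=\kappa g$ and $p_1(1)=g$.

\begin{lem}\label{solve}
Let $\lambda_0\in\R$, and let $F$ be a polynomial in $s$ with real coefficients in $C^\infty[1,\infty)$. Then $\mathcal{L}(\partial_s+\lambda_0)f=F$ has a solution $f$ of the same kind.
\end{lem}

{\it Proof.} We first solve $\mathcal{L}(\lambda)f=F$ for $F\in C^\infty[1,\infty)$. The only singular points are $1$ and $y_*$. Lemma \ref{fuchs} applies at $y=1$ with $c=1/\kappa$. It applies at $y_*$ with $c=(p_1-2\lambda w)/p_0'$, which is not constant in $\lambda$. So we have particular solutions on $[1,y_*)$ and on $(1,\infty)$. We also have homogeneous solutions $e_1,e_2$ on these two intervals, with $e_1(1)=e_2(y_*)=1$. All four are smooth in $y$ and meromorphic in $\lambda$.

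We claim that $e_1,e_2$ are linearly independent when $\lambda$ is negative and large. If not, there is a real solution $f\in C^\infty[1,y_*]$ of $\mathcal{L}(\lambda)f=0$ with a positive maximum. At a maximum point we have $p_0f''\leq0$. We also have $(p_1-2\lambda w)f'\leq0$ there, because the coefficient is positive at $y=1$ and negative at $y_*$. The last term in \eqref{Lform} contributes a negative quantity. This is a contradiction.

Thus the Wronskian of $e_1,e_2$ does not vanish identically in $\lambda$. We add multiples of $e_1,e_2$ to make the two particular solutions agree on $(1,y_*)$. This gives a solution $f_\lambda\in C^\infty[1,\infty)$ which is meromorphic in $\lambda$. For the right side $s^kF$, take the real part of
$$
f=\mathop{\rm Res}_{\lambda=\lambda_0}\ \frac{k!\,e^{(\lambda-\lambda_0)s}f_\lambda}{(\lambda-\lambda_0)^{k+1}}.
$$
It is a polynomial in $s$ and solves the equation. \qed

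A {\it $z$-series} is a formal sum $\sum_{j\geq j_0}z^jP_j(s,\log z)$ with polynomials $P_j$. Its {\it order} is the least $j$ with $P_j\neq0$.

\begin{lem}\label{formal}
Let $\lambda_0\in\R$, let $\hat f$ be a $z$-series, and put $\hat F=\mathcal{L}(\partial_s+\lambda_0)\hat f$.
\begin{itemize}
\item[\rm (i)] If $\hat F=0$ and $\hat f$ has order at least $1$, then $\hat f=0$.
\item[\rm (ii)] If the coefficients of $\hat F$ have bounded degree in $s$, then so do those of $\hat f$.
\item[\rm (iii)] The expansion of $(\Psi_0,\theta_0)$ at $z=0$ is the only pair of $z$-series which solves the Euler equation and for which $\Psi$ has order at least $2$ and $\theta-\frac1{2\kappa}\log(gz)$ has positive order.
\end{itemize}
\end{lem}

{\it Proof.} The operator $\kappa z\partial_z^2+\partial_z$ sends $z^jP(\log z)$ to $z^{j-1}\tilde P(\log z)$. The map $P\mapsto\tilde P$ is a bijection on polynomials unless $j=0$ or $j=1-1/\kappa$. By \eqref{Lform}, $\mathcal{L}(\partial_s+\lambda_0)$ equals $g(\kappa z\partial_z^2+\partial_z)$ plus terms which neither lower the exponent of $z$ nor raise the degree in $s$. So each $P_j$ with $j\geq1$ is determined by $\hat F$ and the preceding coefficients. This gives (i) and (ii).

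For (iii), suppose that the difference of two solutions $\Psi$ has order $j\geq2$. By $E_1=0$, the difference of the two $\theta$ has order at least $j-1$. The terms with exponent $j-2$ in $E_2$ then show that $\kappa z\partial_z^2+\partial_z$ annihilates the leading term of the first difference. This is impossible. So the two $\Psi$ agree, and by $E_1=0$ the two $\theta$ agree. \qed

\section{The boundary layer}\label{Inner}

Near $y=1$ we use the variable $\eta=z/\delta$, and in this section a prime denotes $\partial_\eta$. Put
\begin{align}\label{innervar}
\Psi=b(s)+\delta^2\psi(s,\eta),\qquad\theta=\frac{\nu s}{2\kappa}+\Theta(s,\eta).
\end{align}
With $y=1+\delta\eta$ and $c_1=c_0+\nu/(2\kappa)$, we have
\begin{align}
\delta^{-1}E_1={}&e^{2\kappa\Theta}-g\eta-\tfrac12(\Theta''+\Theta'^2)+\delta^{-1}\big(b_s-(1-2\beta)b\big)\nonumber\\
&+\delta\Big[(\partial_s-\nu\eta\partial_\eta+2\nu-1+2\beta)\psi+\tfrac12\psi'^2-\tfrac g2\eta^2-\frac{d-1}{2y}\Theta'\Big],\label{in1}\\
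E_2={}&\tfrac12\psi''+\Theta'\psi'+(\partial_s-\nu\eta\partial_\eta)\Theta+c_1+\delta\frac{d-1}{2y}\psi'.\label{in2}
\end{align}
Let $\mathcal{I}^n$ be the class of real polynomials in $s$ whose coefficients are smooth functions of $\eta\in\R$ with two properties. Their derivatives of all orders grow at most polynomially as $\eta\to-\infty$. As $\eta\to+\infty$, they have asymptotic expansions $\sum_{j\leq n}\eta^jP_j(\log\eta)$ with polynomials $P_j$.

Let $A$ be as in Proposition \ref{HM}. We define $\Theta_0=\log A$, $\psi_0(0)=0$ and
\begin{align}\label{psi0}
\psi_0'=\nu\eta-(\nu+2c_1)A^{-2}\int_{-\infty}^\eta A^2 .
\end{align}
These functions solve \eqref{in1} and \eqref{in2} when $b=0$ and the terms with a factor $\delta$ are omitted.

\begin{lem}\label{leading}
We have $\Theta_0\in\mathcal{I}^0$, $A^{2\kappa}\in\mathcal{I}^1$ and $\psi_0\in\mathcal{I}^2$. As $\eta\to+\infty$, $\Theta_0=\frac1{2\kappa}\log(g\eta)+O(\eta^{-3})$. For all $k\geq0$,
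$$
\big|\partial_\eta^k\big(\Theta_0'-\sqrt{2g|\eta|}\,\big)\big|\lesssim|\eta|^{-1-k}\ \ (\eta\leq-1),\qquad
|\partial^k_\eta\psi_0|\lesssim\langle\eta\rangle^{2-k}\ \ (\eta\in\R).
$$
\end{lem}

{\it Proof.} At $-\infty$, $A$ solves the Airy equation up to the exponentially small potential $A^{2\kappa}$. So $\Theta_0-\log{\rm Ai}(-(2g)^{1/3}\eta)$ is a constant plus a function which decreases rapidly with all its derivatives. This gives the bound for $\Theta_0'$.

At $+\infty$ the equation has a formal solution $(g\eta)^{1/2\kappa}(1+\sum_{k\geq1}a_k\eta^{-3k})$. The difference $f$ between $A$ and a Borel sum of this series grows at most polynomially, and it satisfies $f''=(4\kappa g+o(1))\eta f+O(\eta^{-N})$ for all $N$. Comparing with $C\eta^{-N}+\epsilon e^\eta$ and letting $\epsilon\to0$, we see that $f$ decreases rapidly. By the equation, so do its derivatives.

Finally, the derivative of $\frac12A'^2+g\eta A^2-A^{2\kappa+2}/(\kappa+1)$ is $gA^2$. Hence
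$$
gA^{-2}\int_{-\infty}^\eta A^2=\frac\kappa{\kappa+1}A^{2\kappa}-\frac12\Theta_0'',
$$
and the assertions on $\psi_0$ follow from \eqref{psi0}. \qed

\begin{lem}\label{innersolve}
Let $n\geq0$.
\begin{itemize}
\item[\rm (i)] For $F\in\mathcal{I}^n$ there is a unique $f\in\mathcal{I}^{n+2}$ with $\frac12f''+\Theta_0'f'=F$ and $f|_{\eta=0}=0$.
\item[\rm (ii)] For $F\in\mathcal{I}^{n+1}$ there is a unique $f\in\mathcal{I}^n$ with $-\frac12f''-\Theta_0'f'+2\kappa A^{2\kappa}f=F$.
\end{itemize}
\end{lem}

{\it Proof.} In (i) we must take $f'=2A^{-2}\int_{-\infty}^\eta A^2F$. This grows at most polynomially at $-\infty$, because $\Theta_0'\geq1$ there. The higher derivatives are controlled by the equation. At $+\infty$ we integrate the expansions.

In (ii) the operator acts on formal series at $+\infty$ as multiplication by $2\kappa g\eta$, plus terms of lower degree. So there is a formal solution. After subtracting a Borel sum of it, we may assume that $F$ decreases rapidly at $+\infty$. Then $AF\in\mathscr{S}(\R)$, and the equation reads
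$$
L_+(Af)=AF,\qquad L_+=-\tfrac12\partial_\eta^2+(2\kappa+1)A^{2\kappa}-g\eta.
$$
The potential of $L_+$ is comparable to $|\eta|$ at both ends. The operator $L_+-2\kappa A^{2\kappa}$ is nonnegative, since it annihilates $A>0$. Hence $L_+$ is positive with compact resolvent, and it is bijective on $\mathscr{S}(\R)$ and on $\mathscr{S}'(\R)$. This gives uniqueness, and a solution with $Af\in\mathscr{S}(\R)$. In particular $A^{2\kappa}f$ is bounded, and
$$
f'=2A^{-2}\int_{-\infty}^\eta A^2(2\kappa A^{2\kappa}f-F)
$$
grows at most polynomially at $-\infty$. \qed

\begin{prop}\label{innerseries}
Let $b=\sum_{m>1}\delta^mb_m(s)$ be a formal series with real polynomials $b_m$. There are unique $\Theta_n\in\mathcal{I}^n$ and $\psi_n\in\mathcal{I}^{n+2}$, $n>0$, with $\psi_n|_{\eta=0}=0$, such that
\begin{align}\label{inner}
\Theta=\sum_{n\geq0}\delta^n\Theta_n,\qquad\psi=\sum_{n\geq0}\delta^n\psi_n
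\end{align}
is a formal solution of $E_1=E_2=0$. The pair $(\Theta_n,\psi_n)$ depends only on the $b_m$ with $m\leq n+1$.
\end{prop}

{\it Proof.} We argue by induction on $n$, expanding $e^{2\kappa\Theta}=A^{2\kappa}e^{2\kappa(\Theta-\Theta_0)}$ and $1/y$ in powers of $\delta$. The coefficient of $\delta^n$ in \eqref{in1} is the equation of Lemma \ref{innersolve}(ii) for $\Theta_n$. Its right side involves only $b_{n+1}$ and terms of lower order, and it belongs to $\mathcal{I}^{n+1}$. The coefficient of $\delta^n$ in \eqref{in2} is then the equation of Lemma \ref{innersolve}(i) for $\psi_n$, with a right side in $\mathcal{I}^n$. \qed

\section{The approximate solution}\label{Approx}

\subsection{Matching}

In \eqref{innervar} and \eqref{inner}, replace each $\Theta_n,\psi_n$ by its expansion at $+\infty$. Then substitute $\eta=z/\delta$ and $\log\eta=\log z-\nu s$. Since $\delta^n\eta^j=\delta^{n-j}z^j$, we obtain
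\begin{align}\label{double}
\hat\Psi=\sum_{m\geq0}\delta^m\hat\Psi_m,\qquad\hat\theta=\sum_{m\geq0}\delta^m\hat\theta_m,
\end{align}
where $\hat\Psi_m,\hat\theta_m$ are $z$-series. With $b_m=0$ for $m\leq1$, we have
\begin{align}\label{orders}
{\rm order}\,(\hat\Psi_m-b_m)\geq2-m,\qquad{\rm order}\ \hat\theta_m\geq-m.
\end{align}
Up to polynomial factors in $s$ and $\log z$, the series $\hat\theta-\frac1{2\kappa}\log(gz)$ is a power series in $z^{1/\kappa}$ and $(\delta/z)^{1/\kappa}$ without constant term. So $e^{2\kappa\hat\theta}$ is well defined. The substitution respects products and derivatives, and therefore \eqref{double} is a formal solution of $E_1=E_2=0$. By Lemma \ref{formal}(iii), $(\hat\Psi_0,\hat\theta_0)$ is the expansion of $(\Psi_0,\theta_0)$. For $m>0$, the series $\hat\Psi_m,\hat\theta_m$ satisfy \eqref{hier1} and \eqref{hier2} formally.

\begin{prop}\label{match}
One can choose $b$ so that \eqref{hier1}--\eqref{hier2} have solutions $\Psi_m,\theta_m$, $m>0$, which are polynomials in $s$, are smooth for $y>1$, and have the expansions $\hat\Psi_m,\hat\theta_m$ as $z\to0$.
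\end{prop}

{\it Proof.} We first examine the dependence on $b$. Consider two choices of $b$ which agree below order $m$, and whose coefficients $b_m$ differ by $q(s)$. By Proposition \ref{innerseries}, the two series $\hat\Psi$ differ by the difference of the two $b$ and by terms $\delta^{m'}z^j$ with $m'+j\geq m+1$. Let $0<m'<m$, and suppose that the two pairs \eqref{double} agree below order $m'$. Then the difference of the two $\hat\Psi_{m'}$ solves the homogeneous equation \eqref{hier2} and has order greater than $1$. By Lemma \ref{formal}(i) it vanishes, and by \eqref{hier1} the two $\hat\theta_{m'}$ agree. By induction, nothing changes below order $m$. The series $\hat\Psi_m$ changes by a solution of the homogeneous equation \eqref{hier2} of the form
\begin{align}\label{hom}
q(s)+(\mbox{a $z$-series of order at least }1).
\end{align}
By Lemma \ref{formal}(i), there is only one such solution.

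We now construct $b_m,\Psi_m,\theta_m$ by induction on $m$. For $0<m\leq1$, \eqref{orders}, Lemma \ref{formal}(i) and \eqref{hier1} give successively $\hat\Psi_m=\hat\theta_m=0$. We take $\Psi_m=\theta_m=0$.

Let $m>1$, and provisionally put $b_m=0$. By the induction hypothesis, $F_m$ is a polynomial in $s$ with the expansion $\mathcal{L}(\partial_s+m\nu)\hat\Psi_m$. By Lemma \ref{formal}(ii), $\hat\Psi_m$ has bounded degree in $s$. Let $\tilde\Psi$ be a Borel sum of $\hat\Psi_m$. Then $F_m-\mathcal{L}(\partial_s+m\nu)\tilde\Psi$ is smooth on $[1,\infty)$ and flat at $y=1$. Lemma \ref{solve} gives an $f$, smooth on $[1,\infty)$, such that $\Psi_m=\tilde\Psi+f$ solves \eqref{hier2}. The Taylor series of $f$ at $y=1$ is a homogeneous solution of the form \eqref{hom} with $q=f(s,1)$. So, after we set $b_m=f(s,1)$, the new series $\hat\Psi_m$ is the expansion of $\Psi_m$. Finally we define $\theta_m$ by \eqref{hier1}. \qed

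\begin{lem}\label{infinity}
For $m>0$, the contributions of $\delta^m\Psi_m$ and $\delta^m\theta_m$ to $\phi$ and $\vartheta$ have the form $\varrho^{2-\alpha+m\alpha\nu}\phi_m$ and $\varrho^{m\alpha\nu}\vartheta_m$. Here $\phi_m,\vartheta_m$ are polynomials in $\log\varrho$ whose coefficients are smooth functions of $\tau\in[0,1)$.
\end{lem}

{\it Proof.} Since $t=\varrho^\alpha\tau$, only the smoothness at $\tau=0$ needs a proof. In the variables $(\varrho,\tau)$, the derivatives $\partial_t$ and $\varrho\partial_\varrho$ become $\varrho^{-\alpha}\partial_\tau$ and $\varrho\partial_\varrho-\alpha\tau\partial_\tau$. So $\varrho^{2\alpha-2}\mathcal{R}_1$ and $\varrho^\alpha\mathcal{R}_2$ have coefficients which are smooth at $\tau=0$. The last term of $\mathcal{R}_1$ carries the factor $\varrho^{2\alpha-4}=\varrho^{3\alpha\nu}$.

Consider the terms of order $\varrho^{m\alpha\nu}$, and assume the result for lower orders. By Proposition \ref{profile}(iii), the first equation expresses $\vartheta_m$ through $\phi_m$, with smooth coefficients and with leading part $-(1+O(\tau))e^{-2\kappa\vartheta_0}\partial_\tau\phi_m/(2\kappa)$. The second equation has leading part $(1+O(\tau))\partial_\tau\vartheta_m+O(\tau^2)\partial_\tau^2\phi_m$. Thus the coefficients of $\phi_m$ solve a linear second order system of ODEs which is regular at $\tau=0$ and has a smooth right side. Every solution of such a system is smooth up to $\tau=0$. \qed

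\subsection{Summation}

Denote $\Lambda=|\log t|$, and let $\ell=t^\beta\delta$ be the thickness of the layer. Note that $\ell^{-2}=t^{2\beta-2}\delta$. For real functions $a,\phi$ and a real vector field $B$, we write $\mathrm{D}=\partial_t+\nabla\phi\cdot\nabla$ and
\begin{align}\label{VKG}
\begin{split}
&V=\phi_t+\tfrac12|\nabla\phi|^2+a^{2\kappa},\qquad K=V-\tfrac12({\rm div}\,B+|B|^2),\\
&G=\mathrm{D}B+(\nabla^2\phi)B+\tfrac12\nabla\Delta\phi .
\end{split}
\end{align}

\begin{prop}\label{approx}
There exist $t_0\in(0,1/2]$ and smooth radial $a\geq0$, $\phi$, $B$ on $(0,t_0]\times\R^d$ with the following properties.
\begin{itemize}
\item[\rm (i)] Let $u_{\rm a}=ae^{i\phi}$ and $R=i\partial_tu_{\rm a}+\frac12\Delta u_{\rm a}-|u_{\rm a}|^{2\kappa}u_{\rm a}$. Then $e^{\langle x\rangle}R$ is negligible. The functions $\phi$, $B$, $e^{\langle x\rangle}a$ and each of their derivatives are bounded by a power of $1/t$, and $a\lesssim1$ for $|x|\geq1$.
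\item[\rm (ii)] $|\nabla^2\phi|+a^\kappa\lesssim1/t$ and $|\mathrm{D}(a^{2\kappa})|\lesssim1+a^{2\kappa}/t$.
\item[\rm (iii)] $K$ and $G$ are negligible for $\eta\geq-\Lambda$. For $\eta\leq-\Lambda$,
$$
|K|+t|\mathrm{D}K|+t^2|G|^2\lesssim\ell^{-2}|\eta|.
$$
\item[\rm (iv)] $K\gtrsim\ell^{-2}|\eta|$ for $\eta\leq-3\Lambda/2$. For $-3\Lambda/2\leq\eta\leq-\Lambda/4$, we have $K\geq-\ell^{-2}$ and $B\cdot x/|x|\gtrsim\ell^{-1}\Lambda^{1/2}$.
\item[\rm (v)] Extend $h$ by $0$ to $[0,1]$. Then $t^{(1-\beta)/\kappa}a(t,t^\beta x)\to h(|x|)^{1/2\kappa}$ uniformly on $\R^d$ as $t\to0$.
\end{itemize}
\end{prop}

{\it Proof.} {\it Step 1: the layer.} Consider the region $-3\Lambda\leq\eta\leq2\delta^{-1/2}$. There $\delta^n\Theta_n$ and $\delta^n\langle\eta\rangle^{k-2}\partial_\eta^k\psi_n$ are $O(\delta^{n/2})$, up to powers of $\Lambda$. Each derivative in $(t,x)$ costs a power of $t$ which is independent of $n$. We take Borel sums of $b$ and of \eqref{inner}, with cutoffs in $t$. Then $\mathcal{R}_1,\mathcal{R}_2$ are negligible in this region.

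{\it Step 2: the exterior.} Consider the region $z\geq\delta^{1/2}$, $\varrho\leq2$. For $y\leq2$ we have $\delta\sim\varrho^{\alpha\nu}$. By \eqref{orders}, $\delta^m\theta_m$ and $\delta^m\partial_y^k\Psi_m$, $k\leq2$, are $O((\delta/z)^m)=O(\varrho^{m\alpha\nu/2})$ there, up to powers of $\Lambda$. For $y\geq2$ we use Lemma \ref{infinity}. Each derivative in $(t,x)$ costs a power of $\varrho$ which is independent of $m$. We take a Borel sum of \eqref{outer}, with cutoffs in $\varrho$ on the terms with $m>0$. By a further cutoff in $1\leq\varrho\leq2$, we pass to
\begin{align}\label{tail}
\phi=0,\quad\vartheta=-\varrho\qquad(\varrho\geq2).
\end{align}
Now $\mathcal{R}_1,\mathcal{R}_2$ are smooth up to $t=0$ for $x\neq0$. They and each of their derivatives are $O(\min(\varrho,1)^N)$ for all $N$.

Next we remove their Taylor series at $t=0$. For $k=1,2,\dots$ in turn, we add to $(\phi,\vartheta)$ a term $t^k(\phi^{(k)}(x),\vartheta^{(k)}(x))$ which cancels the coefficient of $t^{k-1}$ in $(\mathcal{R}_1,\mathcal{R}_2)$. This is possible by the form of \eqref{R12}. A function which is flat at $x=0$ remains so when it is multiplied by one whose derivatives grow at most like powers of $1/\varrho$. So, by induction, $\phi^{(k)},\vartheta^{(k)}$ are radial, are bounded with all their derivatives, and are flat at $x=0$. We add a Borel sum in $t$ of these terms.

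The new $\mathcal{R}_1,\mathcal{R}_2$ obey the same bounds as before and vanish to infinite order at $t=0$. They are negligible for $y\geq2$ by Taylor's formula in $t$. They are negligible for $y\leq2$ because $\varrho\leq2t^\beta$ there. For the same reason the added terms are negligible for $y\leq2$.

{\it Step 3: gluing.} For $\delta^{1/2}\leq z\leq2\delta^{1/2}$, a term $\delta^mz^j$ of \eqref{double} has size $\delta^{m/2}\delta^{(m+j)/2}$, where $m\geq0$ and $m+j\geq0$. By Proposition \ref{match}, the functions of Steps 1 and 2 both have the asymptotic expansion \eqref{double} in this region. So their difference is negligible, and we join them by a cutoff in $z/\delta^{1/2}$. We now have $\phi,\vartheta$ on $\{\eta\geq-3\Lambda\}$ with negligible $\mathcal{R}_1,\mathcal{R}_2$.

{\it Step 4: the cavity.} Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $(-\infty,-2]$, $\chi_0(-3/2)=1/2$ and $\chi_0=1$ on $[-1,\infty)$. Put $\chi=\chi_0(\eta/\Lambda)$. We replace $\psi$ by $\chi\psi$ in \eqref{innervar}, and define
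$$
a=\chi e^\vartheta,\qquad B=\chi\nabla\vartheta .
$$
For $\eta\leq-2\Lambda$ we then have $a=0$, $B=0$ and $\Psi=b(s)$. So $a,\phi,B$ extend smoothly to all of $\R^d$. By Lemma \ref{leading}, $A=O(e^{-c\Lambda^{3/2}})$ for $\eta\leq-\Lambda$, with some $c>0$. Hence $a$ is negligible there, and (i) follows.

For $y\leq2$ we have $|\nabla^2\phi|\lesssim t^{-1}(1+|\Psi_y|+|\Psi_{yy}|)$. The second derivatives of $\Psi_0$ in $y$ and of $\chi\psi_0$ in $\eta$ are bounded, and the higher terms are small by Steps 1 and 2. For $y\geq2$, Proposition \ref{profile}(iii) and Lemma \ref{infinity} give $|\nabla^2\phi|\lesssim1+\varrho^{-\alpha}\lesssim1/t$ and $a\lesssim\varrho^{(1-\alpha)/\kappa}$. The last bound and the leading terms of the two expansions give (v). In particular $a^\kappa\lesssim t^{\beta-1}$. For $\eta\geq-\Lambda$ we have
$$
\mathrm{D}(a^{2\kappa})=\kappa(2\mathcal{R}_2-\Delta\phi)a^{2\kappa},\qquad K=\mathcal{R}_1,\qquad G=\nabla\mathcal{R}_2 .
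$$
This proves (ii) and the first assertion of (iii). The remaining assertions are checked in two cases.

{\it Case 1.} $\eta\leq-2\Lambda$. Here $G=0$, $t\mathrm{D}=\partial_s$ at fixed $y$, and
$$
K=t^{2\beta-2}\big(\tfrac g2(1-y^2)+b_s-(1-2\beta)b\big).
$$
Since $b$ and its $s$-derivatives are $o(\delta)$, we get $K\sim\ell^{-2}|\eta|$ and $t|\mathrm{D}K|\lesssim\ell^{-2}|\eta|$.

{\it Case 2.} $-2\Lambda\leq\eta\leq-\Lambda/4$. Write $O_*(\Lambda^c)$ for a function of $(s,\eta)$ which remains $O(\Lambda^c)$ after any number of applications of $\partial_s$ and $\Lambda\partial_\eta$. All terms with $n>0$ in \eqref{inner} carry a positive power of $\delta$. So Lemma \ref{leading} gives
$$
\chi=O_*(1),\qquad\chi\psi=O_*(\Lambda^2),\qquad\ell B\cdot\frac x{|x|}=\chi\sqrt{2g|\eta|}+O_*(\Lambda^{-1}).
$$
It follows that $\ell^2V=g|\eta|+O_*(\Lambda^{-1})$, $|\nabla\Delta\phi|\lesssim(t\ell)^{-1}$, and
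$$
\ell^2K=(1-\chi^2)g|\eta|+O_*(\Lambda^{-1/2}).
$$
In the variables $(s,\eta)$ we have $t\mathrm{D}=\partial_s+(\partial_\eta(\chi\psi)-\nu\eta)\partial_\eta$, which preserves the classes $O_*$. For small $t_0$ these estimates give (iii) and (iv). \qed

\section{Energy estimates}\label{Energy}

The linearization of \eqref{NLS2} at $u_{\rm a}$, with a source $F$, is
\begin{align}\label{lin}
iv_t+\tfrac12\Delta v=Pv+Q\bar v+F,\qquad P=(\kappa+1)a^{2\kappa},\quad Q=\kappa a^{2\kappa}e^{2i\phi}.
\end{align}
Since $\|Q\|_\infty\sim t^{2\beta-2}$ and $\beta<1/2$, the direct $L^2$ estimate loses a factor $\exp(Ct^{2\beta-1})$. We will show that the true loss is a power of $t$. No symmetry of $v$ is assumed.

Let $L=-\frac12\Delta+V$. For real $f$, an integration by parts gives
\begin{align}\label{form}
\mathcal{Q}(f):=\langle Lf,f\rangle=\tfrac12\|(\nabla-B)f\|_2^2+\int Kf^2 .
\end{align}

\begin{lem}\label{coercive}
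If $t_0$ is small, then for $0<t\leq t_0$ and real $f\in H^1$,
$$
\mathcal{Q}(f)+\|f\|_2^2\sim\|(\nabla-B)f\|_2^2+\ell^{-2}\int_{\eta\leq-\Lambda}|\eta|f^2+\|f\|_2^2 .
$$
\end{lem}

{\it Proof.} Let $-3\Lambda/2\leq\eta\leq-\Lambda$ and $-\Lambda/2\leq\eta_1\leq-\Lambda/4$. We integrate the radial component of $(\nabla-B)f$ along a ray. By Proposition \ref{approx}(iv),
$$
|f(\eta)|\leq e^{-c\sqrt\Lambda(\eta_1-\eta)}|f(\eta_1)|+\ell\int_\eta^{\eta_1}e^{-c\sqrt\Lambda(\tilde\eta-\eta)}|(\nabla-B)f|\,d\tilde\eta .
$$
The radius $\varrho$ is comparable to $t^\beta$ throughout this region. Squaring, averaging in $\eta_1$ and using Young's inequality, we obtain
$$
\frac\Lambda{\ell^2}\int_{-3\Lambda/2\leq\eta\leq-\Lambda}f^2\lesssim\|(\nabla-B)f\|_2^2+\frac\Lambda{\ell^2}e^{-c\Lambda^{3/2}}\|f\|_2^2 .
$$
The last coefficient tends to $0$ as $t\to0$. On this shell $K\geq-\ell^{-2}$, so its negative part in \eqref{form} is absorbed when $\Lambda$ is large. Inside the shell $K\sim\ell^{-2}|\eta|$, and outside it $K$ is negligible. The result follows. \qed

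\begin{lem}\label{L2}
There is a constant $C_0$ with the following property. If $0<t_1<t\leq t_0$ and $v\in C^1([t_1,t];H^\infty)$ solves \eqref{lin} with $v(t_1)=0$, then
$$
\|v(t)\|_2\leq\int_{t_1}^t(t/t')^{C_0}(t')^{-C_0}\|F(t')\|_{H^1}\,dt'.
$$
\end{lem}

{\it Proof.} Let $\mathcal{T}=\mathrm{D}+\frac12\Delta\phi$. For real $f,\tilde f$ we have $\frac d{dt}\langle f,\tilde f\rangle=\langle\mathcal{T}f,\tilde f\rangle+\langle f,\mathcal{T}\tilde f\rangle$. A direct computation gives
$$
\mathcal{T}(\nabla-B)f=(\nabla-B)\mathcal{T}f-(\nabla^2\phi)(\nabla-B)f-Gf .
$$
Hence, by \eqref{form},
$$
\frac d{dt}\mathcal{Q}(f)-2\langle Lf,\mathcal{T}f\rangle=-\big\langle(\nabla^2\phi)(\nabla-B)f+Gf,\ (\nabla-B)f\big\rangle+\int(\mathrm{D}K)f^2 .
$$
Proposition \ref{approx}(ii), (iii) and Lemma \ref{coercive} imply that
\begin{align}\label{comm}
\Big|\frac d{dt}\mathcal{Q}(f)-2\langle Lf,\mathcal{T}f\rangle\Big|\lesssim\frac1t\big(\mathcal{Q}(f)+\|f\|_2^2\big).
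\end{align}

Write $v=e^{i\phi}(v_1+iv_2)$ and $F=e^{i\phi}(f_1+if_2)$ with real components. Then \eqref{lin} becomes
$$
\mathcal{T}v_1=Lv_2+f_2,\qquad\mathcal{T}v_2=-(L+2\kappa a^{2\kappa})v_1-f_1 .
$$
We differentiate
$$
\mathcal{E}=\mathcal{Q}(v_1)+\mathcal{Q}(v_2)+2\kappa\int a^{2\kappa}v_1^2+\|v\|_2^2 .
$$
The principal terms $2\langle(L+2\kappa a^{2\kappa})v_1,Lv_2\rangle$ and $-2\langle Lv_2,(L+2\kappa a^{2\kappa})v_1\rangle$ cancel. The errors in \eqref{comm} and the term $2\kappa\int\mathrm{D}(a^{2\kappa})v_1^2$ are $O(\mathcal{E}/t)$. The derivative of $\|v\|_2^2$ contributes $-4\kappa\int a^{2\kappa}v_1v_2$. Its modulus is at most $4\kappa\|a^\kappa\|_\infty\|a^\kappa v_1\|_2\|v_2\|_2\lesssim\mathcal{E}/t$.

By Lemma \ref{coercive}, $\mathcal{E}$ is a positive quadratic form which dominates $\|v\|_2^2$ up to a constant. By Proposition \ref{approx}(i), it is bounded by $t^{-C}\|v\|_{H^1}^2$. So the source contributes at most $t^{-C}\|F\|_{H^1}\mathcal{E}^{1/2}$. Altogether
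$$
\frac{d\mathcal{E}}{dt}\leq\frac Ct\mathcal{E}+t^{-C}\|F\|_{H^1}\mathcal{E}^{1/2},
$$
and Gronwall's inequality gives the result. Here and below, constants are absorbed into powers of $1/t\geq2$. \qed

\begin{prop}\label{Hk}
Let $k>d$ be even. There is a constant $C_k$ with the following property. Let $N\geq C_k$ and $0<t_1<t_2\leq t_0$. If $v\in C^1([t_1,t_2];H^\infty)$ solves \eqref{lin} with $v(t_1)=0$ and $\|F(t)\|_{H^k}\leq t^N$, then $\|v(t)\|_{H^k}\leq t^{N-C_k}$ on $[t_1,t_2]$.
\end{prop}

{\it Proof.} For $N\geq2C_0$, Lemma \ref{L2} gives $\|v(t)\|_2\leq t^{N-C_0}$. Let $X=\Delta^{k/2}v$ and $Y=\Delta^{k/2-1}v$. Denote by $\mathcal{O}$ any quantity bounded by
$$
t^{-C}\|v\|_{H^k}\big(\|v\|_{H^{k-1}}+\|F\|_{H^k}\big),
$$
with $C$ depending on $k$ but not on $N$. Since $P$ is real and $\Delta Y=X$, we have
\begin{align*}
\frac d{dt}\|X\|_2^2&=2\,{\rm Im}\int Q\bar X^2+\mathcal{O},\\
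\frac d{dt}\int Q\bar X\bar Y&=-\frac i2\int Q(\bar Y\Delta\bar X+\bar X\Delta\bar Y)+\mathcal{O}=-i\int Q\bar X^2+\mathcal{O}.
\end{align*}
So $\mathcal{E}_k=\|X\|_2^2-2\,{\rm Re}\int Q\bar X\bar Y$ satisfies $d\mathcal{E}_k/dt=\mathcal{O}$. We interpolate the intermediate norms between $L^2$ and $H^k$ and use Young's inequality. With a larger $C$, this gives
$$
\|X\|_2^2\leq2\mathcal{E}_k+t^{-C}\|v\|_2^2,\qquad
\frac{d\mathcal{E}_k}{dt}\leq\|X\|_2^2+t^{-C}\big(\|v\|_2^2+\|F\|_{H^k}^2\big).
$$
Thus $d\mathcal{E}_k/dt\leq2\mathcal{E}_k+t^{2N-C'}$ with $C'$ independent of $N$, and $\mathcal{E}_k(t_1)=0$. The result follows from Gronwall's inequality. \qed

\section{Blowup for NLS in $\mathscr{S}$ and in $\mathscr{M}^\mu_{p,1,r}$}\label{Blowup}

\begin{thm}\label{main}
Let $d\geq3$. There exists $\kappa_d$ such that the following holds for every integer $\kappa\geq\kappa_d$. There are $T\in(0,\infty)$, $\beta\in(0,1/2)$ and a radial solution $u\in C([0,T);\mathscr{S}(\R^d))$ of the defocusing equation \eqref{NLS} such that
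\begin{align}\label{limit}
(T-t)^{(1-\beta)/\kappa}\,\big|u\big(t,\sqrt2\,(T-t)^\beta x\big)\big|\ \longrightarrow\ h(|x|)^{1/2\kappa}\qquad(t\to T)
\end{align}
uniformly on $\R^d$. Here $h$ is bounded and continuous, vanishes on $[0,1]$, and is positive on $(1,\infty)$. In particular,
$$
\|u(t)\|_\infty\sim(T-t)^{-(1-\beta)/\kappa}\to\infty.
$$
One can choose $\beta=\beta(\kappa)$ so that $\beta\to2/(d+2)$ as $\kappa\to\infty$. On every flat torus of dimension $d$ there is a smooth solution which blows up in finite time at the same rate.
\end{thm}

{\it Proof.} Fix a profile as in Proposition \ref{profile}, and let $u_{\rm a}$ be given by Proposition \ref{approx}. Let $t_n\to0$, and let $u_n$ be the solution of \eqref{NLS2} with $u_n(t_n)=u_{\rm a}(t_n)\in\mathscr{S}$. It is radial, and it remains in $\mathscr{S}$ as long as it is bounded. The difference $v_n=u_n-u_{\rm a}$ solves \eqref{lin} with $F=-R+\mathcal{N}(v_n)$. Here $\mathcal{N}(v)$ is a polynomial in $u_{\rm a},v$ and their conjugates which is at least quadratic in $v$.

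Let $k>d$ be even. After enlarging $C_k$, we have $\|\mathcal{N}(v)\|_{H^k}\leq t^{-C_k}\|v\|_{H^k}^2$ whenever $\|v\|_{H^k}\leq1$. Let $N\geq3C_k+3$. Choose $T_{k,N}\leq t_0$ so that $\|R(t)\|_{H^k}\leq t^N/2$ for $t\leq T_{k,N}$. Suppose that $\|v_n(t)\|_{H^k}\leq2t^{N-C_k}$ on an interval $[t_n,t']\subset[t_n,T_{k,N}]$. Then
$$
\|F(t)\|_{H^k}\leq\tfrac12t^N+4t^{2N-3C_k}\leq t^N
$$
on that interval, and Proposition \ref{Hk} improves the assumed bound by a factor of $2$. By continuity, $u_n$ exists on $[t_n,T_{k,N}]$ and
\begin{align}\label{vn}
\|v_n(t)\|_{H^k}\leq t^{N-C_k},\qquad t_n\leq t\leq T_{k,N}.
\end{align}

We also need decay in $x$. The functions $u_n,u_{\rm a}$ are uniformly bounded for $|x|\geq1$. For $|x|\leq1$ we have $|u_n|^{2\kappa}+|u_{\rm a}|^{2\kappa}\lesssim t^{-2}$, while $t^{-2}\|v_n\|_2\leq1$. Using $\|\langle x\rangle^{k-1}\nabla f\|_2\lesssim\|\langle x\rangle^kf\|_2+\|f\|_{H^k}$, we obtain
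$$
\frac d{dt}\|\langle x\rangle^kv_n\|_2^2\lesssim1+\|\langle x\rangle^kv_n\|_2^2 .
$$
So $\|\langle x\rangle^kv_n\|_2$ is bounded on $[t_n,T_{k,N}]$, uniformly in $n$.

Fix one pair $(k,N)$ and put $T=T_{k,N}$. By \eqref{vn}, the equation and the Arzel\`a--Ascoli theorem, a subsequence of $u_n$ converges locally uniformly on $(0,T]\times\R^d$. The limit $u$ is a radial $H^k$ solution of \eqref{NLS2}. For every other admissible pair $(k,N)$, the bound \eqref{vn} and the weighted bound pass to $u-u_{\rm a}$ for small $t$. Since $u$ is bounded on compact subintervals of $(0,T]$, regularity and decay propagate to the whole interval. Hence $u\in C((0,T];\mathscr{S})$, and $\|u(t)-u_{\rm a}(t)\|_\infty\to0$ as $t\to0$. By Proposition \ref{approx}(v), the function $\overline{u(T-t,x/\sqrt2)}$ satisfies \eqref{limit}. The function $h$ is bounded by Proposition \ref{profile}(iii). The assertion on $\beta$ follows by letting $\epsilon_0\to0$ in Proposition \ref{profile}.

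For a torus, by the scaling symmetry of the equation we may assume that it contains an embedded ball of radius $3$. In \eqref{tail} take $\vartheta=0$ instead of $\vartheta=-\varrho$. Then $a$ and $\phi$ are independent of $x$ for $\varrho\geq2$, and $B=0$ there. So they define smooth functions on the torus. Section \ref{Energy} and the argument above apply unchanged, with the weights omitted. \qed

\begin{cor}\label{modcor}
Let $d\geq3$, $\kappa\geq\kappa_d$, $1\leq p,r<\infty$ and $0\leq\mu<d/p$. There exists $u_0\in\mathscr{S}$ whose solution of \eqref{NLS} in $\mathscr{M}^\mu_{p,1,r}$ has a finite maximal time of existence $T$, and
$$
\|u(t)\|_{\mathscr{M}^\mu_{p,1,r}}\gtrsim(T-t)^{-(1-\beta)/\kappa}.
$$
If $\mu>d/p-1/\kappa$, then $\|u_0\|_{\mathscr{M}^\mu_{p,1,r}}$ can be taken arbitrarily small.
\end{cor}

The case $\mu=0$, $r=1$ is that of $M^0_{p,1}$. The case $p=2$ shows that, for these $\kappa$, neither the smallness of the data nor the condition $\mu\leq d/2-1/\kappa$ can be removed from the global theorem of \cite{SuWa}, even for the defocusing sign.\medskip

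{\it Proof.} By Bernstein's and H\"older's inequalities,
$$
\Big\|\sum_{j\leq0}f_j\Big\|_\infty\lesssim\sum_{j\leq0}2^{jd/p}\|f_j\|_{M^{[j]}_{p,1}}\lesssim\big\|2^{j\mu}\|f_j\|_{M^{[j]}_{p,1}}\big\|_{\ell^r_j}.
$$
So $\mathscr{S}\subset\mathscr{M}^\mu_{p,1,r}\subset L^\infty$, and the first assertion follows from Theorem \ref{main}. For $j\leq0$, the solution with data $2^{j/\kappa}u_0(2^j\cdot)$ blows up at time $2^{-2j}T$, and
$$
\|2^{j/\kappa}u_0(2^j\cdot)\|_{\mathscr{M}^\mu_{p,1,r}}\leq2^{j\mu}\|2^{j/\kappa}u_0(2^j\cdot)\|_{M^{[j]}_{p,1}}=2^{j(\mu+1/\kappa-d/p)}\|u_0\|_{M^0_{p,1}}.
$$
If $\mu>d/p-1/\kappa$, this tends to $0$ as $j\to-\infty$. \qed

\section{Appendix}

We include the standard fact on regular singular points which was used in Lemma \ref{solve}.

\begin{lem}\label{fuchs}
Let $J$ be an interval containing $0$, and let $F\in C^\infty(J)$. Let $q_1,q_2$ be polynomials in $\lambda$ with coefficients in $C^\infty(J)$. Let $c(\lambda)$ be a polynomial which is not identically equal to a nonpositive integer. If $c(\lambda)\notin\{0,-1,-2,\dots\}$, then
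$$
zf''+(c+zq_1)f'+q_2f=F
$$
has a unique solution $f\in C^\infty(J)$ with a prescribed value $f(0)$. It is a meromorphic function of $\lambda\in\mathbb{C}$ with values in $C^\infty(J)$.
\end{lem}

{\it Proof.} The Taylor coefficients $f_k$ of $f$ satisfy a recursion in which $f_{k+1}$ has the coefficient $(k+1)(k+c)$. So they are uniquely determined and are rational in $\lambda$.

Let $\lambda$ range over a bounded open set, and take $N$ so large that $N+{\rm Re}\,c\geq1$ on it. The remainder $\tilde f=f-\sum_{k\leq N}f_kz^k$ has to solve the same equation with a smooth right side $\tilde F=O(z^N)$. In the class $\tilde f(0)=0$, $\tilde f'=O(z^N)$, this is equivalent to the Volterra equation
$$
\tilde f'(z)=\int_0^1\rho^{c-1}\big[\tilde F(\rho z)-\rho z\,q_1(\rho z)\tilde f'(\rho z)-q_2(\rho z)\tilde f(\rho z)\big]\,d\rho .
$$
The $k$-th iteration gains a factor $C|z|/k$. So the equation has a unique solution on each compact subinterval of $J$, and the solution operator is holomorphic in $\lambda$. The ODE then gives $\partial_z^k\tilde f=O(z^{N+1-k})$, so that $\tilde f\in C^N$. By uniqueness, $f$ does not depend on $N$. Hence $f$ is smooth, and it is meromorphic in $\lambda$ with values in $C^\infty(J)$. \qed

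\end{document}
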